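# Tracy–Widom universality for digital boiling and last passage percolation in all thin rectangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For oriented digital boiling and for last passage percolation, with any i.i.d. weights having all moments, we prove GUE Tracy–Widom fluctuations in $m\times m^a$ rectangles for every $a<1$, with a rate of convergence. The best previous range was $a<3/7$. The proof is a renormalization argument around Brownian last passage percolation.

## 1. Introduction

Let $\omega_{i,t}$ be i.i.d. with variance $\sigma^2>0$, and let $S_i(t)-S_i(t-1)=\omega_{i,t}$. For $\iota\in\{0,1\}$ put
$$H(m,n)=\max_{0=t_0\le\dots\le t_n=m}\ \sum_{i=1}^n\big[S_i(t_i)-S_i(t_{i-1}-\iota)\big],\qquad \Psi(m,n)=\lim_{k\to\infty}\frac{\mathbb E H(km,kn)}k .$$
The limit shape $\Psi$ exists by superadditivity. For $\iota=0$, $h_t(x)=H(t-x,x+1)$ is the height function of oriented digital boiling with general increments. For $\iota=1$, $H$ is ordinary last passage percolation.

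Let $\lambda_n$ be the largest eigenvalue of the $n\times n$ GUE with entries of variance one. Then $\xi_n=n^{1/6}(\lambda_n-2\sqrt n)$ converges to the Tracy–Widom law $F_2$.

**Known results.** For Bernoulli weights and $\iota=0$, Gravner, Tracy and Widom [GTW] and Johansson [J2] proved convergence to $F_2$. The paper [GTW] also obtains the limit $\lambda_n$ for fixed $n$ and general weights; see also [Ba]. Solvable weights [J1, J2] are now known to give the directed landscape [DV].

For general weights, Baik and Suidan [BS] and Bodineau and Martin [BM] proved convergence to $F_2$ when $n=m^a$ with $a$ small. With all moments finite, the range in [BM] is $a<3/7$. McKeown and Zhang [MZ] obtained the directed landscape in the same range, and I know of no result beyond it. Bodineau and Martin suggested that a finer coupling analysis might reach $a<3/4$, and that larger $a$ would need different arguments.

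**Theorem 1.** *Suppose $\omega$ has all moments. For every $\varepsilon>0$ there is $C$, depending on $\varepsilon$ and the law of $\omega$, such that for all $1\le n\le m^{1-\varepsilon}$,*
$$\mathcal W_1\left(\frac{H(m,n)-\Psi(m,n)}{\sigma\, m^{1/2}n^{-1/6}},\ \xi_n\right)\le C\,m^{\varepsilon}\sqrt{n/m},$$
*where $\mathcal W_1$ is the Wasserstein distance. In particular, if $n\to\infty$ and $n\le m^a$ for some $a<1$, the normalized height converges to $F_2$.*

The weights need not have a density. For exponential weights the exact scale exceeds ours by the factor $(1+\sqrt{n/m})^{4/3}$ [J1], so an error of order $\sqrt{n/m}$ is to be expected. The case $n\asymp m$ is not covered.

**Method.** Suppose $N$ rescaled lines are within $\eta N^{1/3}$ in law of $N$ Brownian lines. We show that, after recentering, $KN$ lines are within $\eta(KN)^{1/3}$, up to logarithms. Since $K$ is a small power of $m$, boundedly many steps suffice.

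Put $\tau=K^{-1/3}$. To first order the perturbation is a sum of $\tau^{-5}$ local defects of size $\eta N^{1/3}$, so each must be damped by a factor $\tau^4$. We prove that the factor is at most $|\alpha|\tau^2+|\beta|\tau^3+\tau^4$, for two numbers $\alpha,\beta$ attached to the defect. A two-parameter recentering cancels both.

The tools I borrow are the Brownian Burke theorem [OY], invariance of passage times under the Pitman transform [BBO, DOV], comparison with stationary profiles [CP] and their queueing coupling [FM], bridge resampling [CH], dyadic control of geodesics [BSS], and Lindeberg's replacement method.

## 2. Set-up and reduction to one step

Assume $\mathbb E\omega=0$, $\sigma=1$ and $m$ large. Put
$$q=m/n,\quad \delta=q^{-1/2},\quad K=2\lceil m^\kappa\rceil,\quad N_0=K^9,\quad N_1=K^{c_1},\quad \eta=\delta K^{c_1+2}.$$
Here $c_1$ is a large absolute integer, fixed in Section 7. The number $\kappa>0$ is so small that $K^{c_1+2}\le m^{\varepsilon/4}$, and $K^C\eta\le1$ for each of the finitely many absolute exponents $C$ below.

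A *polylog* is a fixed power of $\log m$, and $\ell$ denotes a polylog that may change from line to line. Both $X\lesssim Y$ and $X=\tilde O(Y)$ mean $|X|\le\ell Y$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(m^{-p})$ for every $p$.

Thicknesses and positions are bounded by a power of $m$. (In maximizations against two-sided Brownian motions, larger positions are excluded by Gaussian tails.) Passage times have polynomially bounded second moments. Exceptional events therefore contribute $O(m^{-p})$ to expectations, and we omit these terms.

**Kernels.** A *profile* is an upper semicontinuous function $\mathbb R\to[-\infty,\infty)$, not identically $-\infty$. Restricting it to a set means setting it to $-\infty$ elsewhere. Products are max-plus:
$$(kk')(x,z)=\sup_y\,[k(x,y)+k'(y,z)],\qquad\langle f,g\rangle=\sup(f+g),$$
and similarly for $fk$ and $kg$.

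**Models.** Line $i$ of a *model* is the kernel
$$X_i(y+i)-X_i(x+i-1-\iota/q)-(y-x)-2+a+b(y-x)\quad\text{for }y\ge x-1,$$
and $-\infty$ otherwise. Either $X_i(t)=\delta S_i(qt)$, linearly interpolated, or the $X_i$ are independent Brownian motions and $\iota=0$. We call the increments of the $X_i$ the *noise*. The *gauge* $(a,b)$ must satisfy $a\lesssim\eta N_0^{-2/3}$ and $b\lesssim\eta N_0^{-1/3}$. The Brownian model with zero gauge is $B$.

A *slab* $M_l$ of thickness $l$ is the product of $l$ consecutive lines of $M$, or any horizontal translate of it. The reflected kernel $M_l(-y,-x)$ has the law of a slab. A *system* is a product of independent slabs, possibly from different models. Since paths cross,
$$k(x,y)+k(x',y')\ge k(x,y')+k(x',y)\qquad(x\le x',\ y\le y').\tag{1}$$

**Published inputs.** Besides the Burke theorem, stated in Lemma 5, we use two facts.

* **(F1)** $B_l(x,x+z)$ has the law of $\sqrt{l+z}\,\lambda_l-2l-z$ [Ba, GTW]. Also $\mathbb P(|\xi_l|>x)\le Ce^{-cx^{3/2}}$ uniformly in $l$, by [LR] and Gaussian concentration.
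* **(F2)** For each $p>2$, a walk can be coupled to a Brownian motion so that their maximal distance up to time $L$ exceeds $x\in[L^{1/p},L^{1/2}]$ with probability at most $C_pLx^{-p}$ (Komlós–Major–Tusnády and Major; see [BM]). Thus at zero gauge we may couple so that $|M_l-B_l|\le 2l\delta K$ w.o.p.

**Distance.** A function $V$ of profiles is a *test* on an interval if, for some probability measure $\pi$ on profiles supported there,
$$|V(u)-V(u')|\le\int|\langle u,g\rangle-\langle u',g\rangle|\,\pi(dg).\tag{2}$$
Property (2) passes from $V$ to $u\mapsto\mathbb EV(uk)$ for any random kernel $k$, with $g$ replaced by $kg$. For systems of thickness $l$ let
$$d_W(k,k')=\sup|\mathbb EV(fk)-\mathbb EV(fk')|,$$
where the supremum is over profiles $f$ and tests $V$ on $[-Wl^{2/3},Wl^{2/3}]$. This distance is unchanged if both gauges are shifted by the same amount.

We propagate two properties of a model $M$, each required for all $N_0\le l\le N$.

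* $(\mathrm R_N)$: w.o.p., $M_l(x,y)+(y-x)^2/4l\lesssim l^{1/3}$ whenever $|y-x|\le Kl^{2/3}$.
* $(\mathrm H_N)$: $d_D(M_l,B_l)\lesssim\eta l^{1/3}$ for every polylog $D$.

**Theorem 2.** *Let $N\in[N_1,m^9]$ be a power of $K$, and let $M$ satisfy $(\mathrm R_N)$ and $(\mathrm H_N)$. After a gauge change of size $(\tilde O(\eta N^{-2/3}),\tilde O(\eta N^{-1/3}))$, it satisfies $(\mathrm R_{KN})$ and $(\mathrm H_{KN})$.*

**Proof of Theorem 1.** By (F2), the walk model has both properties at $N_1$. After boundedly many applications of Theorem 2 it has them at $N=m^9$, in some gauge $(a,b)$. Now $M_n(0,0)=\delta H(m,n)-(2-a)n$, and $B_n(0,0)$ has the law of $n^{1/3}\xi_n$. Their Wasserstein distance is $\tilde O(\eta n^{1/3})$, by $(\mathrm H_N)$ if $n\ge N_0$ and by (F2) otherwise. It remains to show that
$$g_\infty:=\lim_k\frac{\mathbb EM_{kn}(0,0)}{kn}=\frac{\delta\Psi(m,n)}n-2+a$$
is $\tilde O(m^{-2})$.

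Superadditivity and $(\mathrm R_N)$ give $g_\infty\ge-\ell N^{-2/3}$. For the upper bound we argue in the spirit of [A]. Let $Z_j$ be the largest gauged weight of a $j$-step lattice path from the origin. Lemma 3 below, with $\theta=0$, gives $\mathbb EZ_j\le\ell N^{1/3}$ for $j<N$. Burkholder's inequality, exposing one antidiagonal at a time, gives $\|Z_j-\mathbb EZ_j\|_{12}\le Cj^{7/12}$. Cutting a path at its midpoint, which has $j+1$ possible positions, yields $\mathbb EZ_{2j}\le2\mathbb EZ_j+Cj^{2/3}$. Iterate from a multiple $j\in[N/2,N)$ of $m+n$. This gives
$$g_\infty\le(q+1)\big(\mathbb EZ_j/j+Cj^{-1/3}\big)\le \ell m^{-2}.\qquad∎$$

## 3. Geodesics and Brownian tools

**Lemma 3.** *$B$ satisfies $(\mathrm R_N)$ for all $N$. If $M$ satisfies $(\mathrm R_r)$ with $r\ge N_0$, there is $\mathcal E\lesssim r^{1/3}$ such that w.o.p., for all $l\le r$, $|\theta|\le Kr^{-1/3}/8$ and $x,y$,*
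$$M_l(x,y)\le\theta(y-x)+l\theta^2+\mathcal E,\qquad M_l(x,x-2l\theta)\ge-l\theta^2-\mathcal E.\tag{3}$$

*Proof.* For $B$, use (F1), a union bound over a fine grid, and Taylor expansion. The cubic error is $O(K^3)=O(N_0^{1/3})$. For $l<N_0$, (3) transfers to every model by (F2) and the bound on the gauge.

For $l\ge N_0$, (3) follows from $(\mathrm R_r)$ when $|y-x|\le Z:=Kl^{2/3}$. If $y-x>Z$, then (1) gives
$$M_l(x,y)-M_l(x,y-\tfrac Z2)\le M_l(y-Z,y)-M_l(y-Z,y-\tfrac Z2)\le-\frac{Z^2}{8l}\le-|\theta|\frac Z2.$$
Iterate this. The case $y-x<-Z$ is symmetric. ∎

Whenever the next lemma is used at scale $r$, the models satisfy $(\mathrm R_r)$ and the model changes $O(1)$ times in any $r$ consecutive lines.

**Lemma 4.** *In a system of thickness $l\ge r$, the following holds w.o.p. If a path has endpoints with $y-x\lesssim lr^{-1/3}$, and its weight is within $\tilde O(r^{1/3})$ of optimal, then it moves by $\tilde O(r^{2/3})$ across any $r$ or fewer consecutive lines.*

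*Proof.* Take a piece crossing $l'\ge r$ lines with displacement $-2l'\theta$, where $\theta\lesssim r^{-1/3}$. Suppose that at some level it is at signed distance $\Delta$ from its chord. Put $t=r^{-1/3}\operatorname{sgn}\Delta$. Bound its two parts from above by (3), with $\theta-t$ and $\theta+t$, and bound the optimum from below along the chord. This gives
$$-l'\theta^2+l't^2-2t\Delta\ge-l'\theta^2-\tilde O(l'r^{-2/3}).$$
So $\Delta\lesssim l'r^{-1/3}$, with a polylog independent of $\theta$.

Split the path repeatedly near the middle until the pieces cross $O(r)$ lines. Each of the $O(\log m)$ generations changes the slope by $\tilde O(r^{-1/3})$. Finally, apply the bound at every level of the last pieces. ∎

This proof uses only (3), with $\theta\lesssim r^{-1/3}$. It remains valid if $O(1)$ other kernels obeying those bounds are inserted, provided we never split inside them. One example is a *mixture* of two systems $k,k'$ of thickness $r$: the kernel equal to $k(x,y)$ for $x$ in some set and to $k'(x,y)$ for other $x$.

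By Lemma 4, replacing about $r$ lines changes such passage times by $\tilde O(r^{1/3})$. The lemma also lets us restrict intermediate positions to a window. Replacing slabs one at a time then shows:

$(*)$ A product of $\tilde O(1)$ slabs of thickness between $r/2$ and $r$ (and at least $N_0$), from models satisfying $(\mathrm H_r)$, is within $\tilde O(\eta r^{1/3})$ of a Brownian slab in $d_D$, for every polylog $D$.

For a function $F$, let $[F](x,y)=F(y)-F(x)$ if $x\le y$, and $-\infty$ otherwise. Brownian motions below are two-sided and considered up to additive constants.

**Lemma 5.** *Let $L=B_l$, let $F_0$ be an independent Brownian motion with drift $\theta>-1$, and put $F_1=F_0L$. Then $F_1$ is a Brownian motion with drift $\theta$. There is a Brownian slab $L^*$, independent of $F_1$, with*
$$[F_0]L=L^*[F_1],\qquad F_0(x)=-\max_y\,[L^*(x,y)-F_1(y)].\tag{4}$$

*Proof.* It suffices to treat one line $X$ in unsheared coordinates, where $F_0$ has drift $1+\theta$. Put $Y=F_0-X$, $S(y)=\max_{x\le y}Y(x)$, $F_1=X+S$ and $X^*=F_0-S$. The Brownian Burke theorem [OY] says that $(F_1,X^*)$ has the law of $(F_0,X)$.

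The second identity is Pitman's formula $S(x)=\min_{y\ge x}(2S-Y)(y)$. The first reduces to
$$\max_{[x,y]}Y=S(x)+S(y)+\max_{[x,y]}(Y-2S).$$
This is clear if $S(x)=S(y)$. Otherwise the two maxima are $S(y)$ and $-S(x)$. ∎

If $\theta=o(1)$, then (F1) shows that w.o.p.
$$\text{the maximizers in }(F_0L)(y)\text{ lie within }l|\theta|/2+\tilde O(l^{2/3})\text{ of }y+2l\theta.\tag{5}$$

**Lemma 6.** *Let $L=B_l$, $l\ge N_0$ and $1\le W\le l^{1/4}$. There are Brownian motions $F^\pm$ with drifts $\pm\theta$, where $\theta\lesssim Wl^{-1/3}$, with these properties.*

*(a) W.o.p., for every $f$ on $[-Wl^{2/3},Wl^{2/3}]$, the increments of $fL$ in that window lie between those of $F^-$ and $F^+$.*

*(b) For each $z$, the increments of $F^+$ left of $z$ are independent of those of $F^-$ right of $z$.*

*Proof.* Take independent Brownian motions $F_0^-$ and $\tilde F$ with drifts $-\theta$ and $\theta$. By the Burke theorem, $F_0^+=\tilde F[F_0^-]$ is Brownian with drift $\theta$. Put $F^\pm=F_0^\pm L$. For $\theta=\ell Wl^{-1/3}$, (5) places the maximizers for $F^\pm$ on either side of the window, and (1) gives (a). By (4), $F^+=(\tilde FL^*)[F^-]$, which gives (b). ∎

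The *envelope* of $L$ at $z$ is the function equal to $F^+-F^+(z)$ left of $z$ and to $F^--F^-(z)$ right of $z$. Its two halves are independent Brownian motions with drift. Increments of $fL$ directed away from $z$ dominate those of the envelope. On intervals of length $O((\theta\log m)^{-2})$ the Girsanov density is bounded w.o.p., so drifts can be removed there at the cost of a constant factor.

Let $\mathcal N(h,t)$ be the number of cells $[jt^2,(j+1)t^2)$ that meet $\{h\ge\max h-t\}$.

**Lemma 7.** *For $f,g$ on the window of Lemma 6 and $t\ge1$, we have $\mathbb E\mathcal N(fB_l+g,t)\lesssim W^3$.*

*Proof.* Cover the window by $\tilde O(W^3)$ intervals $J$ of length $(\theta\log m)^{-2}$. We may assume $t^2\le|J|$. Suppose the cell at $z$ is counted because of a point $x\in J$. Then the sum of $g$ and the envelope at $z$ is, at $x$, within $t'=Ct\log m$ of its maximum over $J$.

Remove the drift, so that the envelope becomes one fixed Brownian motion $Z$. Add a tent at $z$ of height $3t'$ and half-width $(t'\log m)^2$. This costs another constant factor and forces the maximizer into the support of the tent. So the cell is counted with probability at most a constant times the probability that the leftmost maximizer of $Z+g$ on $J$ is within $(t'\log m)^2$ of $z$. Sum over $z$ and $J$. ∎

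## 4. Exchanging a block

A *block* of thickness $r\ge N_0$ is a system $k$ such that $d_D(k,B_r)\lesssim\eta r^{1/3}$ for all polylogs $D$ and all translates. Its *layers* $A,A'$ are the $r'=\ell_*r$ lines on each side of it, where $\ell_*$ is a polylog chosen below. We require each layer to be a product of slabs of thickness $r$ from models satisfying $(\mathrm H_r)$, and all models to satisfy $(\mathrm R_{r'})$.

A geodesic of $AkA'$ is *tame* if its displacement is at most $D_0r'^{2/3}$. We choose the polylog $D_0$, independently of $\ell_*$, to cover two cases: pieces of longer geodesics of slope at most $r'^{-1/3}$ (Lemma 4), and geodesics from a Brownian profile of drift at most $r'^{-1/3}$ in absolute value (by (5)).

**Lemma 8.** *There exist $\ell_*$, $t$ and $\rho\in q^{-1}\mathbb Z$ with $r^{2/3}\le t^2\le\rho\lesssim r^{2/3}$, and a random set of cuts in $\rho\mathbb Z$, as follows. Whether $z$ is a cut is decided by a translation-covariant rule from the noise of the layers within $\rho/3$ of $z$. Call an interval $J$ between consecutive cuts a segment, and let $J^\circ$ consist of its points at distance at least $t^2/2$ from its ends. Then w.o.p.:*

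*(a) segments have length at most $\rho\log^2m$;*

*(b) for every mixture $k$ of two given blocks, each tame geodesic of $AkA'$ enters and leaves $k$ in the same $J^\circ$;*

*(c) passage times of a block between points of $J^\circ$ are attained by paths staying at distance at least $2$ from the ends of $J$.*

*Proof.* Take $\ell_*\ge D_0^3$. Choose $t\lesssim r^{1/3}$ larger than the error in (3) for the blocks, and such that $t^2/4$ exceeds the displacement bound of Lemma 4 at scale $r$. Then (c) follows by planarity, using the geodesics from each end of $J^\circ$ to itself.

Tame geodesics passing near $z$ have both endpoints to the left of $x^*=z+\ell r'^{2/3}$, with $\ell$ independent of $\ell_*$. Put $z^-=z-t^2\log^4m$. Declare $z$ a cut if
$$A(x^*,z^-)\ge A(x^*,x)+t\quad\text{and}\quad A'(z^-,x^*)\ge A'(x,x^*)+t\qquad\text{for all }|x-z|\le t^2 .$$
Compute these passage times using only noise within $\rho/3$ of $z$. For $\rho$ large, w.o.p. this changes nothing. By (1), the inequalities persist when $x^*$ is moved left. So a tame geodesic crossing the block within $t^2$ of $z$ would gain by crossing at $z^-$ instead. This proves (b).

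For a Brownian layer and $\ell_*$ large, Lemma 6 shows that each of the two conditions holds, even with $2t$ in place of $t$, with probability at least $1/2-o(1)$. By $(*)$ and reflection, each holds for the actual layer with probability at least $1/3$. Distinct $z$ are independent, which proves (a). ∎

**The estimate for one segment.** Consider a system containing $AkA'$, an input $f$ and a test $V$, such that the relevant geodesics are tame. Fix a segment $J$, and condition on all noise except that of the block in $J$. Let $f'$ be the profile entering the block. For a terminal profile $g$, let $g'$ be the backward profile on the other side of the block. By Lemma 8, w.o.p.
$$\langle\text{output},g\rangle=\max\big(c_g,\langle u,g'|_{J^\circ}\rangle\big),\qquad u=(f'|_{J^\circ})k,$$
where $c_g$, the contribution of the other segments, is fixed by the conditioning.

W.o.p. $u\le\max_{J^\circ}f'+\mathcal E$. Call $g$ *active for $J$* if $\max_{J^\circ}f'+\max_{J^\circ}g'+\mathcal E\ge c_g$. On profiles $u$ obeying this bound, $V$ satisfies (2) with $\pi$ restricted to the active $g$. Extend it to all $u$ with the same Lipschitz bound. By the definition of a block,
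$$\text{replacing }k\text{ by }B_r\text{ on }J\text{ changes the conditional mean of }V\text{ by }\tilde O\big(\eta r^{1/3}\pi(\text{active})\big).\tag{6}$$

**Lemma 9.** *Suppose the system has thickness $l$, and $f,V$ live on $[-Wl^{2/3},Wl^{2/3}]$ with $8W^3r'\le l$. Replacing the whole block by $B_r$ changes $\mathbb EV$ by*
$$\tilde O\Big(\eta r^{1/3}\,\mathbb E\!\int\mathcal N(h,\ell r^{1/3})\,\pi(dg)\Big).$$
*Here $h$ is the sum of the forward and backward profiles at either edge of the block, after the replacement.*

*Proof.* Replace one segment at a time and use (6). The optimal values for all mixtures agree up to $\tilde O(r^{1/3})$, and $B_r\lesssim r^{1/3}$ on $J\times J$. So if $g$ is active for $J$, then $h$ comes within $\tilde O(r^{1/3})$ of its maximum on $J$. Each cell meets $\tilde O(1)$ segments. ∎

**Lemma 10.** *Let $M$ satisfy $(\mathrm H_N)$ and $(\mathrm R_l)$.*

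*(a) If $D$ is a polylog, $l_1,l_2\lesssim N$, and $l/N$ exceeds a large polylog, then $d_D(M_{l_1}B_{l-l_1-l_2}M_{l_2},B_l)\lesssim\eta N^{1/3}$.*

*(b) If $K^{30}\le l\le N$, then $d_{K^5}(M_l,B_l)\le K^C\eta l^{1/3}$.*

*Proof.* (a) Work outward from the Brownian middle. If $l'$ lines of $M$ remain at one end, replace the innermost $\min(N,\lfloor l'/(\ell_*+1)\rfloor)$ of them by Lemma 9. Stop when this number falls below $N_0$. There are $\tilde O(1)$ steps.

At each step the block adjoins a Brownian slab of thickness at least $l/3$, and near-optimal paths stay within $\tilde O(l^{2/3})$ of the origin. Lemma 7, or its reflection, therefore bounds the expected count by $\tilde O(1)$. Replace the last $\tilde O(N_0)$ lines using (F2). By Lemma 4 and the gauge bound, this costs $\tilde O(\eta N_0^{1/3})$.

(b) First replace the middle half in blocks of thickness $r=\lfloor l/K^{16}\rfloor$. Near-optimal paths stay within $\tilde O(K^5l^{2/3})$ of the origin, so trivially $\mathcal N\le K^C$. Then proceed as in (a), with $r$ in place of $N$. The number of steps and the expected counts are at most $K^C$. ∎

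**Lemma 11.** *If $N\ge N_1$, then $(\mathrm R_N)$ and $(\mathrm H_N)$ imply $(\mathrm R_{KN})$.*

*Proof.* Fix $N<l\le KN$ and $|y-x|\le Kl^{2/3}$. Divide the lines into $O(K^4)$ slabs of thickness comparable to $r=N/K^3$. Let $Y_j$ be the passage time plus $(y-x)^2/4l$ when the first $j$ slabs come from $M$ and the others from $B$. By Lemma 4, the geodesics stay within $\tilde O(K^4r^{2/3})$ of $x$. Choose $t\lesssim l^{1/3}$ such that w.o.p. $|Y_0|\le t$ and replacing one slab changes $Y_j$ by at most $t$.

Fix $p$ and put $\Phi(Y)=\min(e^{|Y|/t},m^p)$. Let $Y'$ be $Y_{j-1}$ with slab $j$ resampled. On $[Y'-t,Y'+t]$, the function $\Phi$ has Lipschitz constant at most $e\Phi(Y')/t$. Conditioning on $Y'$ and the other slabs, Lemma 10(b) gives
$$\mathbb E\Phi(Y_j)\le(1+K^C\eta)\,\mathbb E\Phi(Y_{j-1}).$$
Hence $\mathbb E\Phi(Y_j)=O(1)$, and $\mathbb P(|Y_j|>pt\log m)=O(m^{-p})$. Take a union bound over a fine grid of pairs $(x,y)$. ∎

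## 5. Local resampling

Let $L_1,\dots,L_4$ be Brownian slabs of thickness $R=\Lambda^3$. Between $L_2$ and $L_3$ place a Brownian slab $\mathsf C=AB_NA'$, consisting of a block and its layers.

Given another block $k$ of thickness $N$, define the *defect* $\mathsf C'$ as follows. If a segment of length at most $\rho\log^2m$ starts at $0$, replace $B_N$ on that segment by an independent copy of $k$. Otherwise $\mathsf C'=\mathsf C$.

Choose $T_0\lesssim N^{2/3}$ so large that $T_0/100$ exceeds both $2\rho\log^2m$ and the horizontal extent of tame geodesics, and $\sqrt{T_0}/10$ exceeds their absolute weights. Assume that $R/N$ exceeds a large polylog, so that the geodesics considered below are tame. We also allow $\mathsf C=\mathsf C'$ to be absent, in which case $T_0=1$ and $R\ge N_0$ is arbitrary.

Fix a polylog $D$. Let $\mathsf T=L_1L_2\mathsf CL_3L_4$ and $\mathsf T'=L_1L_2\mathsf C'L_3L_4$, both restricted to $|y-x|\le D\Lambda^2$.

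### A representation with two Brownian lines in the middle

Let $F_0,G_5$ be independent Brownian motions with drifts $-\vartheta$ and $\vartheta$, where $\vartheta\Lambda$ is a large polylog. Put
$$F_1=F_0L_1,\quad F_2=F_1L_2,\quad F=F_2\mathsf C,\quad F'=F_2\mathsf C',\quad G_4=L_4G_5,\quad G=L_3G_4 .$$
By Lemma 5 and its reflection,
$$\mathsf S:=[F_1]L_2\mathsf CL_3[-G_4]=L_2^*\mathsf C^*[F][-G]L_3^* .$$
Explicitly,
$$\mathsf S(s,s')=\max_{z_1\le z_2\le z_3}\big[P_s(z_1)+Q(z_2)+P'_{s'}(z_3)\big],\tag{7}$$
where $P_s=L_2^*\mathsf C^*(s,\cdot)-F$, $Q=F+G$ and $P'_{s'}=L_3^*(\cdot,s')-G$.

For some polylog $D_1$, w.o.p.
$$\mathsf T(x,y)=\max_{|s-x|,\,|s'-x|\le D_1\Lambda^2}\big[L_1(x,s)+\mathsf S(s,s')+L_4(s',y)\big].\tag{8}$$
To see this, note that $[F_1]$ and $[-G_4]$ obey (3) with $l=0$ and $\mathcal E\le\Lambda$ for $|\theta|\le\vartheta/2$. By Lemma 4, geodesics with or without these two factors stay within $D_1\Lambda^2$ of $x$, where $D_1$ does not depend on $\vartheta$. In that range $L_1(x,\cdot)-F_1$ is nondecreasing, by (1) and (5). So inserting $[F_1]$ gains nothing, and likewise for $[-G_4]$. The same proof gives (8) for $\mathsf T'$, with $\mathsf S'$ defined using $\mathsf C'$.

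Realize $L_1$ as a function of $F_1$ and an independent uniform variable $U_1$, and $L_4$ as a function of $G_4$ and $U_4$. Then $F,G,L_2^*,\mathsf C^*,L_3^*,U_1,U_4$ and $k$ are independent.

Call the noise of $\mathsf C^*$ in $|x|\le T_0/2$ the *core*, and take a spare independent copy of it. For $T\ge T_0$ let $I=[-T,T]$. Let $\mathcal F_T$ be generated by:

* $L_2^*,L_3^*,U_1,U_4$ and the spare core;
* the noise of $\mathsf C^*$ outside the core;
* the increments of $F$ and $G$ between points outside $(-T,T)$.

These $\sigma$-fields decrease in $T$. Given $\mathcal F_T$, the functions $F$ and $G$ on $I$ are independent Brownian bridges. Tameness gives two locality properties, both w.o.p.

**(L1)** $F'-F$ vanishes outside $[-T_0/10,T_0/10]$ and is bounded by $\sqrt{T_0}$. It is a function of $k$, the core, and the increments of $F$ on $[-T_0,T_0]$, and this function does not depend on the drift. Indeed, the inversion formula in (4) recovers from these data the profiles at all levels of $\mathsf C$, and hence its noise, in $|x|\le T_0/4$.

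**(L2)** Resampling $B_N$ on the segment starting at $0$ does not change the data generating $\mathcal F_T$. Indeed, it changes the profiles at all levels of $\mathsf C$ only in $|x|\le T_0/4$.

### The bad event

Choose a polylog $D_2$ such that, when $|s|\ge D_2\Lambda^2$ and $|s-s'|\le2D_1\Lambda^2$, the optimal paths for (7), for $\max P_s$ and for $\max P'_{s'}$ avoid $[-\Lambda^2,\Lambda^2]$. This is possible by Lemma 4, (5) and the ordering of geodesics. Call $(s,s')$ *near* if $|s|\le D_2\Lambda^2$ and $|s-s'|\le2D_1\Lambda^2$. For near pairs, near-optimal paths stay within $\tilde O(\Lambda^2)$ of $0$.

Choose $T_*\le\Lambda^2$ with $\Lambda^2\lesssim T_*$, so small that the drifts of $F$, $G$ and the envelopes for this window can be removed on $[-T_*,T_*]$. Let $T_0\le T\le T_*$ and $\mu=\sqrt T\log^2m$. By Lemma 6, w.o.p. the functions in (7) oscillate by $o(\mu)$ on $I$.

The *frozen* configuration is obtained by interpolating $F$ and $G$ linearly on $I$ and using the spare core. It is $\mathcal F_T$-measurable. W.o.p., in the relevant range, the frozen functions $P_s,Q,P'_{s'}$ equal the true ones off $I$ and are within $\mu$ of them on $I$.

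Let $\mathcal J_i$ be the event that, for some near pair, a triple with $z_i\in I$ is within $100\mu$ of optimal in the frozen version of (7). We include in $\mathcal J_1$ the event that, for some near pair, the frozen $P_s$ comes within $100\mu$ of its global maximum on $I$. We include the same event for $P'_{s'}$ in $\mathcal J_3$. Put
$$\mathcal B_T=\mathcal J_2\cap(\mathcal J_1\cup\mathcal J_3)\in\mathcal F_T,\qquad w=\max_I(F+G),\qquad w'=\max_I(F'+G).$$

**Proposition 12.** *(a) W.o.p., $\mathsf T'=\mathsf T$ off $\mathcal J_2$, while on $\mathcal J_2\setminus\mathcal B_T$,*
$$\mathsf T=\max(\mathsf a,\mathsf b+w),\qquad\mathsf T'=\max(\mathsf a,\mathsf b+w').$$
*The kernels $\mathsf a,\mathsf b$ are $\mathcal F_T$-measurable and do not depend on $k$. Also $\mathsf b(x,y)=-\infty$ unless $x\lesssim\Lambda^2$.*

*(b) $\mathbb P(\mathcal B_T)\lesssim(T/\Lambda^2)^2$.*

*Proof of (a).* Pairs that are not near are unaffected by freezing and by the defect. For a near pair put
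$$u=L_2^*[F_2]\mathsf C(s,\cdot),\qquad u'=L_2^*[F_2]\mathsf C'(s,\cdot),\qquad g=[-G]L_3^*(\cdot,s').$$
Then $\mathsf S=\langle u,g\rangle$ and $\mathsf S'=\langle u',g\rangle$. The difference $u'-u$ vanishes off $[-T_0/10,T_0/10]$ and is bounded by $\mu$. So $\mathsf S'=\mathsf S$ off $\mathcal J_2$.

Now suppose neither $\mathcal J_1$ nor $\mathcal J_3$ holds. By (4), $F_1(s)=-\max P_s$, so $F_1$ equals its frozen version. Hence so does $L_1$, and similarly $L_4$. Let $\mathsf a_0$ be the maximum in (7) over triples avoiding $I$. Put $c=\max_{z\le-T}P_s$ and $c'=\max_{z\ge T}P'_{s'}$. These quantities equal their frozen versions. Triples with $z_1\in I$ or $z_3\in I$ lose at least $90\mu$, so
$$\mathsf S=\max(\mathsf a_0,c+c'+w).$$

We claim the same formula for $\mathsf S'$, with $w'$. It is immediate if $\max_I(u+g)<\mathsf S-10\mu$, since both sides then equal $\mathsf a_0$. Otherwise $\max_IP_s<c$, or there would be a near-optimal triple with $z_1=z_2\in I$. So $u-F=c$ on $I$, and similarly $g-G=c'$ on $I$.

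The function $\varphi=L_2^*[F_2](s,\cdot)-F_2$ is nondecreasing, and $u=(F_2+\varphi)\mathsf C$. By tameness,
$$\varphi(y-T_0/10)\le u(y)-F(y)\le\varphi(y+T_0/10),$$
and the same bounds hold for $u'-F'$. Taking $y=\pm T_0$ shows that $\varphi=c$ on $[-0.9T_0,0.9T_0]$. Therefore $u'-F'=c$ on $I$, which proves the claim. Substitute into (8).

*Proof of (b).* We bound $\mathcal J_1\cap\mathcal J_2$. The event $\mathcal J_2\cap\mathcal J_3$ is symmetric, using the envelopes of $L_3^*$ and $L_2\mathsf C$.

Maximizing over $z_3$ turns (7) into $\max_{z_1\le z_2}[P(z_1)+\tilde Q(z_2)]$, where $\tilde Q=F+g$ and $g=L_3[-G_4](\cdot,s')$. Let $\hat u$ be the envelope of $L_2^*\mathsf C^*$ at $0$, and $\hat g$ the backward envelope of $L_3$ at $0$. Then $\hat u,F,\hat g$ are independent. Normalize all functions to vanish at $0$, and put $\hat P=\hat u-F$ and $\hat Q=F+\hat g$. For every near pair, increments of $P$ and $\tilde Q$ directed away from $0$ dominate those of $\hat P$ and $\hat Q$.

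We claim that w.o.p. on $\mathcal J_1\cap\mathcal J_2$,
$$\hat P(z_1)+\hat Q(z_2)< C\mu\quad\text{if }0\le z_1\le z_2\le T_*\ \text{ or }\ -T_*\le z_1\le z_2\le0.\tag{9}$$
Consider the positive side. The event $\mathcal J_2$ gives $\hat Q\le O(\mu)$ on $[0,T_*]$, because $z_2$ may be moved right. The event $\mathcal J_1$ gives a pair $(P,\tilde Q)$ and a point $z^*\ge0$ with
$$P(z_1)+\tilde Q(z_2)\le\tilde Q(z^*)+O(\mu)\quad\text{for all }z_1\le z_2.$$
In particular $P\le O(\mu)$ to the left of $z^*$. (In the extra case included in $\mathcal J_1$, this last bound holds with $z^*=\infty$.) If $z_1\le z^*$, both terms in (9) are at most $O(\mu)$. If $z_1>z^*$, then
$$\hat P(z_1)+\hat Q(z_2)\le P(z_1)+\tilde Q(z_2)-\tilde Q(z^*)+\hat Q(z^*)\le O(\mu).$$
The negative side follows by exchanging the roles of $(P,\mathcal J_1)$ and $(\tilde Q,\mathcal J_2)$.

The two halves of (9) are independent and symmetric. So it suffices to show that the positive half has probability $\tilde O(\mu^2/T_*)$. Remove the drifts. Let $S$ be the running maximum of $\hat P$ from $0$, and put $Y=C\mu-S-\hat Q$. We need $Y$ to stay positive until time $T_*$. Both $\hat P$ and $\hat P+\hat Q=\hat u+\hat g$ have variance $2$ per unit time. Hence
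$$(Y+S-\hat P)^2-(S-\hat P)^2$$
is a martingale. It starts at $(C\mu)^2$ and is at least $Y^2$ until $Y$ hits $0$. So $Y$ reaches $y=\sqrt{T_*}/\log m$ before $0$ with probability at most $(C\mu/y)^2$. In each time interval of length $y^2$, $Y$ increases by $y$ with conditional probability bounded below. Thus w.o.p. it leaves $(0,y)$ before $T_*$. ∎

## 6. The effect of one defect

We attach two numbers to the block $k$. Use Brownian scaling to make $T_0=1$; the unit of height is then $\tilde O(N^{1/3})$. Let $\chi,\chi'$ be the increments of $F+G$ and $F-G$ across $[-1,1]$. Put
$$\zeta=\max_{[-1,1]}(F+G)-Q(-1),\qquad\zeta'=\max_{[-1,1]}(F'+G)-Q(-1).$$
Let $\mathbb E_0$ denote expectation when $F_2$ and $G$ have zero drift, and define
$$\Gamma(\phi)=\mathbb E_0\int_\zeta^{\zeta'}\phi(z,\chi,\chi')\,\mathbf 1\{|z|,|\chi|,|\chi'|\le\log m\}\,dz .$$
W.o.p. $\chi$, $\chi'$ and $Q(-1)$ do not depend on the block noise in the exchanged segment. So (6) gives
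$$\Gamma(\phi)\lesssim\eta\sup|\phi|,\tag{10}$$
with the supremum over the indicated box. Define
$$\alpha(k)=\eta^{-1}\Gamma\big(z(z-\chi)\big),\qquad\beta(k)=\eta^{-1}\Gamma\big(z(z-\chi)\chi'\big).$$
Both are $\tilde O(1)$, and neither depends on $R$ or $D$.

Now embed the five slabs in a larger system with input $f$ and test $V$. Assume that near-optimal paths cross them with displacement at most $D\Lambda^2$. For $v\in\rho\mathbb Z$, let $\Delta_v(k)$ be the change in $\mathbb EV$ caused by the defect placed at $v$ instead of $0$. Since $v\in q^{-1}\mathbb Z$, these defects are translates of one another in law.

Let $f',g'$ be the forward and backward profiles just outside the five slabs. Call $g$ *active at $v$* if the maximum of $f'(x)+g'(y)$ over $|y-x|\le D\Lambda^2$ drops by at most $\ell\Lambda$ when we also require $|x-v|\le\ell\Lambda^2$. Here $\ell$ is a large polylog. Let $\pi_v$ be the $\pi$-measure of such $g$. It is independent of the five slabs.

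**Proposition 13.** *Take at most three blocks $k_i$ and numbers $c_i\lesssim1$. Put $\bar\alpha=\sum c_i\alpha(k_i)$, $\bar\beta=\sum c_i\beta(k_i)$ and $\tau=(N/R)^{1/3}$. Then*
$$\sum_ic_i\Delta_v(k_i)\lesssim\eta N^{1/3}\big(|\bar\alpha|\tau^2+|\bar\beta|\tau^3+\tau^4\big)\,\mathbb E\pi_v .$$

*Proof.* Take $v=0$ and condition on the noise outside the five slabs. Let $T$ run over the numbers $2^jT_0\log^4m\le T_*$, $j\ge0$. Partition the probability space into $\mathcal B=\bigcap_T\mathcal B_T$ and the events
$$\mathcal G_T=\mathcal B_T^c\cap\bigcap_{T'>T}\mathcal B_{T'}\in\mathcal F_T .$$
By Proposition 12(b), $\mathbb P(\mathcal B)\lesssim\tau^4$ and $\mathbb P(\mathcal G_T)\lesssim(T/\Lambda^2)^2$.

By (L2), $\mathcal B$ is w.o.p. determined without the block noise in the exchanged segment, so (6) applies on $\mathcal B$. Any $g$ active for that segment is w.o.p. active at $0$. Thus $\mathcal B$ contributes $\tilde O(\eta N^{1/3}\tau^4\pi_0)$.

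On $\mathcal G_T\setminus\mathcal J_2$ the defect has no effect. On $\mathcal G_T\cap\mathcal J_2$, Proposition 12(a) shows that $V$ changes by $\psi(w')-\psi(w)$, where $\psi$ is $\mathcal F_T$-measurable and does not depend on $k_i$. W.o.p. the finite entries of $\mathsf T$ and $\mathsf T'$ are $\tilde O(\Lambda)$. Truncate them at that level when defining $\psi$. Then only active $g$ respond to $w$, so $|\psi'|\le\pi_0$.

Again scale so that $T_0=1$. Let $\mathsf p_s$ be the centered Gaussian density of variance $2s$, and put $\bar{\mathsf p}(x,z)=\mathsf p_{T-1}(x-z)-\mathsf p_{T-1}(x+z)$. For a level $t$ put $x_\pm=t-Q(\pm T)$, and let $y$ be the increment of $F-G$ across $I$. Given $\mathcal F_T$, the processes $F+G$ and $F-G$ are independent bridges. By (L1) and the reflection principle,
$$\mathbb E[\psi(w')-\psi(w)\mid\mathcal F_T]=\int_{x_\pm>0}\psi'(t)\,\Gamma(\phi_t)\,dt,\tag{11}$$
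where
$$\phi_t(z,\chi,\chi')=\frac{\bar{\mathsf p}(x_-,z)\,\bar{\mathsf p}(x_+,z-\chi)}{\mathsf p_{2T}(x_+-x_-)}\cdot\frac{\mathsf p_{2T-2}(y-\chi')}{\mathsf p_{2T}(y)} .$$
Indeed, with $z=t-Q(-1)$, the difference $\mathbf 1_{w\le t}-\mathbf 1_{w'\le t}$ equals $\mathbf 1_{\zeta\le z}-\mathbf 1_{\zeta'\le z}$ times the indicator that $Q\le t$ on $I\setminus[-1,1]$. The cutoff in $\Gamma$ discards only an exceptional event.

The function $\bar{\mathsf p}(x,z)$ is odd in $z$. Hence Taylor expansion on the box gives
$$\phi_t=z(z-\chi)\big(e_0(t)+e_1(t)\chi'\big)+\mathrm{Rem}_t,$$
$$\int|e_0|\,dt\lesssim T^{-1},\qquad\int|e_1|\,dt\lesssim T^{-3/2},\qquad\int\sup|\mathrm{Rem}_t|\,dt\lesssim T^{-2}.$$
To check these bounds, note that w.o.p. $x_+-x_-$ and $y$ are $O(\sqrt T\log m)$. The ratio $\mathsf p_{T-1}(x_-)\mathsf p_{T-1}(x_+)/\mathsf p_{2T}(x_+-x_-)$ is at most a constant times a Gaussian density in $t$. Each derivative costs $\tilde O(T^{-1/2})$ after integration, and every remainder term carries at least four derivatives.

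By (10) and (11), in the original units, $\mathcal G_T$ contributes at most
$$\ell\,\eta N^{1/3}\pi_0\Big(\frac T{\Lambda^2}\Big)^2\Big[|\bar\alpha|\frac{T_0}T+|\bar\beta|\Big(\frac{T_0}T\Big)^{3/2}+\Big(\frac{T_0}T\Big)^2\Big].$$
Sum over the $O(\log m)$ values of $T$. ∎

## 7. Linearization

Let $M'$ satisfy $(\mathrm H_N)$ and $(\mathrm R_{KN})$. Put
$$r=N/K^{21},\qquad\tilde M=M'_{N-r}B_r,\qquad\Omega=[-K^2N^{2/3},K^2N^{2/3}].$$
By $(\mathrm H_N)$ and Lemma 4, $\tilde M$ is a block. Its Brownian lines turn closeness in $d$ into closeness in total variation.

**Lemma 14.** *Fix an absolute constant $c$, and take $c_1$ large enough. For every $f$ on $\Omega$, the laws of $f\tilde M$ and $fB_N$ on $\Omega$ are within $K^{-c}$ in total variation.*

*Proof.* Let $u=fB_{N-r}$ and $u'=fM'_{N-r}$, restricted to $2\Omega$. Put $c'=c+20$ and $r_2=r/K^{9c'}$. We have $r_2\ge N_0$ if $c_1\ge30+9c'$.

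By Lemma 4 and rerouting in the last $r_2$ lines, both profiles vary by $\tilde O(r_2^{1/3})$ over distance $r_2^{2/3}$. On a grid of that mesh, every function that is $1$-Lipschitz for the mean absolute difference is a test. Lemma 10(b) and Kantorovich duality therefore give a coupling with $\sup|u-u'|\le e\lesssim r_2^{1/3}$, except with probability $K^{C+9c'}\eta$.

Put $T=r^{2/3}K^{-c'}$. Change $u$ into $u'$ on one interval of length $T$ at a time. There are $O(K^{16+c'})$ steps. Let $u_0,u_1$ be consecutive profiles, differing on the middle half of an interval $I$ of length $2T$.

Use the construction of Section 5, centered on $I$, with $\mathsf C$ absent. Take $L_1L_2$ to be the last $r$ lines of $B_{N-r}$, and $L_3L_4=B_r$. Condition on $\mathcal F_T$ and on everything below $L_3$, including $u'$. Only the bridge $G|_I$ remains random.

An optimal path for $u_i$ is within $2e\le\mu$ of optimal for $u$, so it yields a near-optimal triple in (7). Off $\mathcal J_2$ it has $z_2\notin I$, and the two outputs agree. Off $\mathcal J_3$ it has $z_3\notin I$, and $L_4$ equals its frozen version. In that case the two outputs are the same function of $w_i=\max_I(u_i+G)$.

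Write $G=G^\perp+Z\varphi$, where $\varphi$ is the trapezoid equal to $1$ on the middle half of $I$ and to $0$ at its ends, and $Z$ is an independent Gaussian of variance $T/4$. Given $G^\perp$,
$$w_i(Z)=\max(b_i+Z,\Theta(Z)),$$
where $|b_1-b_0|\le e$ and $\Theta$ is nondecreasing and $1$-Lipschitz. Say $b_1\ge b_0$. Let $s(z)\in[0,e]$ be the least $s\ge0$ with $w_0(z+s)=w_1(z)$. It is nondecreasing in $z$, because $\Theta(z+s)-z$ is nonincreasing in $z$. So the density of $Z+s(Z)$ at $y$ is at most the maximum of the density of $Z$ on $[y-e,y]$. The laws of $w_0$ and $w_1$ are therefore within $O(e/\sqrt T)$.

Each step costs $\mathbb P(\mathcal B_T)+O(e/\sqrt T)\lesssim K^{-2c'}$. Sum over the steps. ∎

Let $M$ be the model in Theorem 2. By Lemma 11 it satisfies $(\mathrm R_{KN})$. Fix a polylog $D$, and a thickness $l\le KN$ with $l/N$ exceeding a large polylog. Fix $f$ and $V$ on $[-Dl^{2/3},Dl^{2/3}]$. Write $l=l_1+j_*N+l_2$ with $\ell_*N\le l_1,l_2\lesssim N$, and put
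$$\Phi(M')=\mathbb EV\big(fM_{l_1}M'_{j_*N}M_{l_2}\big),\qquad\nu(M')=\big(\alpha(\tilde M),\beta(\tilde M)\big),\qquad\|x\|=K^{2/3}|x_1|+K^{1/3}|x_2| .$$

**Proposition 15.** *For at most three models $M^{(i)}$ satisfying $(\mathrm H_N)$ and $(\mathrm R_{KN})$, and numbers $c_i\lesssim1$,*
$$\sum_ic_i\big[\Phi(M^{(i)})-\Phi(B)\big]\lesssim\eta l^{1/3}\Big(1+\Big\|\sum_ic_i\nu(M^{(i)})\Big\|\Big).$$

*Proof.* Steps 1–3 treat one model $M'$, and each has total error $\tilde O(\eta N^{1/3})$. By Lemma 4 we may restrict positions at slab boundaries to $\Omega$.

*Step 1: replace each of the $j_*\le K$ slabs $M'_N$ by $\tilde M$.* Apply Lemma 9 to its last $r$ lines. The count is $\mathcal N(h,t)$, where $t=\ell r^{1/3}$ and $h=f'M'_{N-r}+g'$, with $f',g'$ independent of $M'_{N-r}$. Summing over cells $J$,
$$\mathcal N(h,t)\le\sum_J\min\Big\{1,\Big(2-\frac{\max h-\max_Jh}t\Big)^+\Big\}\le4\,\mathcal N(h,2t).$$
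The middle expression is $K^C/t$ times a test. So Lemmas 10(b) and 7 give $\mathbb E\mathcal N(h,t)\lesssim K^6$. The total cost is $\tilde O(K^7\eta r^{1/3})=\tilde O(\eta N^{1/3})$.

Next translate each walk slab by at most $1/q$, so that all copies of $\tilde M$ have the same law. By Lemma 4, a geodesic needs changing only in the first and last $N_0$ lines of each slab. The total cost is $O(K^2N_0\delta)\le\eta$.

*Step 2: linearize over slabs.* Replace the copies of $\tilde M$ by $B_N$, from last to first. As a function of the profile entering slab $j$, the effect of replacing it is bounded by $K^C\eta N^{1/3}$, by Lemma 10(b). By Lemma 14, the law of that profile changes by at most $K^{1-c}$ if the earlier copies of $\tilde M$ are made Brownian. The exponent $C$ does not depend on $c$, and we fix $c=C+10$. Up to the allowed error, $\Phi(M')-\Phi(B)$ is therefore the sum over $j$ of the effect of a single $\tilde M$ in position $j$, with the other $j_*-1$ slabs Brownian.

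*Step 3: linearize over segments.* Put $j'=\min(j,j_*+1-j)$. Terms with $j'\lesssim1$ are $\tilde O(\eta N^{1/3})$, by Lemmas 9 and 7.

For the other $j$, exchange the $O(K^2)$ segments in $\Omega$ one at a time. Given the layers and the entering profile, the outputs of distinct segments are independent, by Lemma 8(c). Each exchange has conditional effect $\tilde O(\eta N^{1/3})$, by (6). By Lemma 14, the other segments can be made Brownian at total variation cost $O(K^{2-c})$. Thus
$$\Phi(M')-\Phi(B)=\sum_j\sum_v\Delta_{j,v}(\tilde M)+\tilde O(\eta N^{1/3}),$$
where $\Delta_{j,v}$ is the effect of one defect at $v$ in slab $j$.

*Step 4: sum the defects.* For slab $j$ use Proposition 13 with $R=\lfloor j'/4\rfloor N$, so that $\tau\asymp j'^{-1/3}$. Its displacement assumption holds by Lemma 4.

Let $h$ be the sum of the forward and backward profiles at the bottom of the five slabs. If $g$ is active at $v$, then $h$ comes within $\tilde O(\Lambda)$ of its maximum at distance $\tilde O(\Lambda^2)$ from $v$. This level has a Brownian slab of thickness at least $l/3$ on one side, and near-optimal paths stay within $\tilde O(l^{2/3})$ of the origin. Lemma 7 gives $\sum_v\mathbb E\pi_v\lesssim\tau^{-2}$. The total is therefore at most
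$$\ell\,\eta N^{1/3}\sum_{j'\le j_*}\big(|\bar\alpha|+|\bar\beta|j'^{-1/3}+j'^{-2/3}\big)\lesssim\eta l^{1/3}\big(K^{2/3}|\bar\alpha|+K^{1/3}|\bar\beta|+1\big).\qquad∎$$

## 8. Proof of Theorem 2

For $\gamma\in\mathbb R^2$ with $|\gamma|\lesssim1$, let $B^\gamma$ be the Brownian model with gauge $\eta(\gamma_1N^{-2/3},\gamma_2N^{-1/3})$. Let $M^{-\gamma}$ be $M$ with this gauge subtracted. Both satisfy $(\mathrm H_N)$. Such a gauge change alters the error in $(\mathrm R_{KN})$ by only $o(l^{1/3})$. So the cuts, $T_0$ and the definition of $\nu$ can be fixed once for all these models, independently of $\gamma$ and $D$.

Apply Lemma 10(a) to $M^{-\gamma}$. By gauge invariance of $d_D$,
$$\Phi(B^\gamma)=\mathbb EV(fB^\gamma_l)+\tilde O(\eta N^{1/3}),$$
while $\Phi(M)=\mathbb EV(fM_l)$.

Take $l=KN$, let $f$ be supported at $0$, and use the tests $u(0)$ and $u(l^{2/3})$. The gauge $\gamma$ shifts them by exactly $\eta l^{1/3}K^{2/3}\gamma_1$ and $\eta l^{1/3}(K^{2/3}\gamma_1+K^{1/3}\gamma_2)$. Proposition 15 therefore gives
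$$\Big\|\sum_ic_i\gamma^{(i)}\Big\|\lesssim1+\Big\|\sum_ic_i\nu(B^{\gamma^{(i)}})\Big\|.\tag{12}$$

Let $\mathcal L$ be the matrix with columns $(\alpha_1,\beta_1)=\nu(B^{(1,0)})$ and $(\alpha_2,\beta_2)=\nu(B^{(0,1)})$. Its entries are $\tilde O(1)$. Applying (12) to $(1,0)$ gives $1/\alpha_1\lesssim1$. Applying it to $(0,1)-c(1,0)$, with $c=\alpha_2/\alpha_1$, gives
$$K^{2/3}|c|+K^{1/3}\lesssim1+K^{1/3}|\beta_2-c\beta_1| .$$
Hence $1/\det\mathcal L\lesssim1$ and $\alpha_2\lesssim K^{-1/3}$. In particular, $\mathcal L^{-1}$ has entries $\tilde O(1)$, and $\|\mathcal Lx\|\lesssim\|x\|$ for all $x$.

Put $\gamma=\mathcal L^{-1}\nu(M)$ and $\gamma'=\mathcal L^{-1}\nu(B^\gamma)$. Both are $\tilde O(1)$. Since
$$\nu(B^\gamma)-\gamma_1'\,\nu(B^{(1,0)})-\gamma_2'\,\nu(B^{(0,1)})=0,$$
inequality (12) gives $\|\gamma-\gamma'\|\lesssim1$. Therefore
$$\|\nu(M)-\nu(B^\gamma)\|=\|\mathcal L(\gamma-\gamma')\|\lesssim1 .$$

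Now apply Proposition 15 to $M$ and $B^\gamma$, with coefficients $1$ and $-1$. It gives
$$d_D(M_l^{-\gamma},B_l)=d_D(M_l,B_l^\gamma)\lesssim\eta l^{1/3}$$
for every polylog $D$ and all $l\le KN$ with $l/N$ above a polylog. For smaller $l$, the same bound follows from $(\mathrm H_N)$ for $M^{-\gamma}$ and $(*)$. So $M^{-\gamma}$ satisfies $(\mathrm H_{KN})$ and $(\mathrm R_{KN})$. This proves Theorem 2, and with it Theorem 1. ∎
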